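\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\Op{\operatorname{Op}}
\newcommand\Ran{\operatorname{Ran}}
\newcommand\cN{\mathcal N}
\newcommand\cT{\mathcal T}
\newcommand\cU{\mathcal U}
\newcommand\cX{\mathcal X}
\newcommand\cJ{\mathcal J}
\newcommand\cE{\mathcal E}
\newcommand\fm{\mathfrak m}
\newcommand\ang[1]{\langle #1\rangle}
\renewcommand\Re{\operatorname{Re}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Restriction theorem with trapping]{Spectral Measure and Restriction Theorem on Trapping Asymptotically Hyperbolic Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

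\begin{abstract}
Chen and Hassell proved that on a nontrapping asymptotically hyperbolic manifold the spectral measure of $(\Delta-n^2/4)_+^{1/2}$ maps $L^p$ to $L^{p'}$ for every $p<2$, with the same growth in the frequency as on hyperbolic space. We allow arbitrary trapping. For $p$ between the Stein--Tomas exponent and $2$, we show that this estimate holds with the optimal constant $O((2-p)^{-1})$ if and only if two conditions are met: compactly supported quasimodes are at best logarithmic, and along each geodesic the linearized flow has norm at most $e^R$ for a total time $O(R)$. Nothing is assumed about the dimension, the curvature, conjugate points or evenness.

Below the Stein--Tomas exponent we give a sufficient condition. As an application, the restriction theorem holds under normally hyperbolic trapping for every $p<2$ other than the Stein--Tomas exponent.
\end{abstract}

\maketitle

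\section{Introduction}

Let $(X,g)$ be an asymptotically hyperbolic manifold of dimension $n+1\ge2$, with positive Laplacian $\Delta$, and let $dE_P(\lambda)$ be the spectral measure of
$$P=(\Delta-n^2/4)_+^{1/2}.$$
We ask which kinds of trapping are compatible with the restriction theorem of Chen and Hassell \cite{CH}.

\subsection{Asymptotically hyperbolic manifolds}
As in \cite{MM,CH}, $X$ is the interior of a compact manifold with boundary $\partial X$, near which
$$g=x^{-2}\big(dx^2+g_0(x)\big).$$
Here $x$ is a boundary defining function and $g_0(x)$ is a smooth family of metrics on $\partial X$. The metric is \emph{even} if $g_0$ is a smooth function of $x^2$. The \emph{trapped set} $K\subset S^*X$ is the union of the bounded orbits of the geodesic flow $\varphi_t$.

\subsection{Restriction theorem via spectral measure}
Put
$$p_c=\frac{2(n+2)}{n+4},\qquad q_c=p_c',\qquad \mu(q)=\max\Big\{\frac n2\Big(\frac12-\frac1q\Big),\ \frac n2-\frac{n+1}q\Big\}.$$
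Chen and Hassell showed that if $K=\emptyset$ then
\begin{equation}\label{restr}
\|dE_P(\lambda)\|_{L^p\to L^{p'}}\le C_p\,\lambda^{2\mu(p')}
\end{equation}
for $1\le p<2$ and large $\lambda$. For $p\le p_c$ this is the analogue of the Stein--Tomas theorem. The range $p_c<p<2$ has no Euclidean counterpart. On hyperbolic space, Germain and L\'eger \cite{GL} found that $C_p$ has size $(2-p)^{-1}$ as $p\to2$. The low energy estimates of \cite[Section 4]{CH} make no use of the nontrapping hypothesis, so we consider only large $\lambda$.

\subsection{Results in the presence of trapping}
Guillarmou, Hassell and Sikora \cite{GHS} observed, in the asymptotically conic setting, that elliptic trapping can destroy the restriction estimate. Han \cite{Han} proved restriction estimates on convex cocompact hyperbolic manifolds whose limit set has dimension less than $n/2$. Anker, Germain and L\'eger \cite{AGL} treated all convex cocompact surfaces, with a loss of $\lambda^\epsilon$.

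The strongest published result that we know is due to Huang, Sogge, Tao and Zhang \cite{HSTZ}: \eqref{restr} holds on even asymptotically hyperbolic surfaces of negative curvature. Following Burq, Guillarmou and Hassell \cite{BGH}, they combine a logarithmic resolvent bound with an estimate on spectral windows of width $1/\log\lambda$. On closed manifolds such window estimates are due to Huang and Sogge \cite{HS} in negative curvature, and to Zhang \cite{Zh} for Anosov flows. These positive results give sufficient conditions only, and they all concern hyperbolic flows without conjugate points.

\subsection{Main results}
For a unit speed geodesic $\gamma$, let $\Phi_\gamma(t)$ be the linear map $(\cJ(0),\cJ'(0))\mapsto(\cJ(t),\cJ'(t))$ on normal Jacobi fields. Set
$$\cN(R)=\sup_\gamma\big|\{t\in\RR:\ \|\Phi_\gamma(t)\|\le e^R\}\big|,\qquad R\ge1.$$
We consider two conditions.
\begin{itemize}
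\item[(J)] $\cN(R)\le CR$ for all $R\ge1$.
\item[(Q)] For each compact $\Omega\subset X$, all large $\lambda$, and all smooth $f$ supported in $\Omega$,
$$\|f\|_{L^2}\le C_\Omega\,\frac{\log\lambda}{\lambda}\,\big\|(\Delta-n^2/4-\lambda^2)f\big\|_{L^2}.$$
\end{itemize}
Condition (Q) follows from a cutoff resolvent bound $O(\lambda^{-1}\log\lambda)$, which is the best bound compatible with trapping (cf.\ \cite{BBR}). Condition (J) is weaker than uniform exponential growth of $\Phi_\gamma$, which can fail even without trapping. For instance, if a geodesic on a nontrapping surface carries a Jacobi field that decays at both ends, then the linearized flow from time $-t$ to time $t$ stays bounded.

\begin{theorem}\label{thm:main}
On any asymptotically hyperbolic manifold the following are equivalent.
\begin{itemize}
\item[(i)] There are $C,\lambda_0$ such that, for $\lambda\ge\lambda_0$ and $p_c<p<2$,
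$$\|dE_P(\lambda)\|_{L^p\to L^{p'}}\le\frac{C}{(p-p_c)(2-p)}\,\lambda^{n(1/p-1/2)}.$$
\item[(ii)] There are $C,\lambda_0$ such that, for $\lambda\ge\lambda_0$ and all $\Omega\subset X$ of finite measure,
$$\|1_\Omega\,dE_P(\lambda)\,1_\Omega\|_{L^2\to L^2}\le C\log\big(2+\lambda^{n/2}|\Omega|\big).$$
\item[(iii)] Conditions {\rm(J)} and {\rm(Q)} hold.
\end{itemize}
There is no asymptotically hyperbolic manifold on which the factor $(2-p)^{-1}$ in {\rm(i)} can be replaced by $o((2-p)^{-1})$.
\end{theorem}

If the dependence of the constant on $p$ is ignored, linear growth of $\cN$ is replaced by subexponential growth.

\begin{theorem}\label{thm:subexp}
If \eqref{restr} holds for every $p\in(p_c,2)$, then $\cN(R)=e^{o(R)}$ as $R\to\infty$. Under {\rm(Q)} the converse is true.
\end{theorem}

For $p<p_c$ we use a different dynamical condition.
\begin{itemize}
\item[(E)] For each compact $\Omega$ there are $C,\kappa>0$ such that, for all $z$ and $R$, the directions in $S^*_zX$ whose geodesics stay in $\Omega$ for $|t|\le R$ have measure at most $Ce^{-\kappa R}$.
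\end{itemize}

\begin{theorem}\label{thm:super}
Assume {\rm(E)}, and assume that for every $\epsilon>0$ condition {\rm(Q)} holds with $\lambda^\epsilon$ in place of $\log\lambda$. Then \eqref{restr} holds for $1\le p<p_c$.
\end{theorem}

The next result applies to every exponent.

\begin{theorem}\label{thm:transfer}
Assume {\rm(Q)} and let $2<q\le\infty$. Then \eqref{restr} holds for $p=q'$ if and only if, for some $A\ge1$ and all large $\lambda$,
\begin{equation}\label{window}
\big\|1_{[\lambda,\lambda+1/\log\lambda]}(P)\big\|_{L^2\to L^q}\le A\,\lambda^{\mu(q)}(\log\lambda)^{-1/2}.
\end{equation}
One may take $C_p=C\big(A^2+(2-p)^{-1}\big)$.
\end{theorem}

We call $K$ \emph{normally hyperbolic} if $\RR_+K$ is a smooth symplectic submanifold of $T^*X\setminus0$ and there is a continuous invariant splitting $TS^*X|_K=TK\oplus E^u\oplus E^s$, with $E^u\ne0$, such that $E^u$ is expanded and $E^s$ contracted exponentially faster than any vector in $TK$.

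\begin{corollary}\label{cor}
Statement {\rm(i)} of Theorem~\ref{thm:main} holds in each of the following cases.
\begin{itemize}
\item[(a)] $K$ is empty or normally hyperbolic. Here \eqref{restr} holds for all $p\in[1,2)\setminus\{p_c\}$.
\item[(b)] $K$ is hyperbolic, and the topological pressure of $-\frac12\log J^u$ is negative, $J^u$ being the unstable Jacobian. Conjugate points are allowed.
\item[(c)] $X$ has negative curvature and satisfies {\rm(Q)}. Here \eqref{restr} holds for all $p\in[1,2)$.
\end{itemize}
Case {\rm(c)} includes all negatively curved asymptotically hyperbolic surfaces, even or not, and the convex cocompact hyperbolic manifolds of any dimension with line porous limit set.
\end{corollary}

\begin{remark}
We do not obtain a geometric characterization for $p\le p_c$. In particular we do not know whether (E) can be dropped from Theorem~\ref{thm:super}. Outside case (c) we do not reach the exponent $p_c$, which \cite{CH} covers when $K=\emptyset$. Proposition~\ref{prop:endpoint} shows that this exponent also constrains conjugate points.
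\end{remark}

\subsection{Outline of the paper}
Section~\ref{sec:model} discusses a model, and Section~\ref{sec:prelim} collects preliminaries. In Section~\ref{sec:trunc} we cut off a generalized eigenfunction at a logarithmic distance beyond the turning point of each angular mode. This produces a single $L^2$ quasimode, and replaces the comparison manifold and half-localized resolvent bounds of \cite{HSTZ}. Section~\ref{sec:escape} bounds the mass of this quasimode.

In Section~\ref{sec:beams} we show that under (J) the quasimode has mass $O(\log N)$ on any $N$ Gaussian beams. Gaining a logarithm from non-recurrent beams is an idea of Canzani and Galkowski \cite{CG}. Section~\ref{sec:packets} converts this into an $L^q$ bound by a variant of the Kakeya--Nikodym method of Blair and Sogge \cite{BS}. Sufficiency, necessity and Corollary~\ref{cor} are proved in Sections~\ref{sec:suff}, \ref{sec:nec} and \ref{sec:examples}.

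\section{The model space $\RR\times M$}\label{sec:model}

Let $(M,g_M)$ be any closed $n$-manifold, and let $X=\RR\times M$ with
$$g=d\tau^2+\cosh^2\tau\,g_M.$$
Each geodesic lies in a totally geodesic immersed hyperbolic plane, the product of $\RR$ with a geodesic of $M$. Hence $\|\Phi_\gamma(t)\|\ge\cosh t$, which gives (J). Along geodesics $(\sinh\tau)''=\sinh\tau$. So a geodesic that stays in a compact set for $|t|\le R$ has $|\dot\tau(0)|\le Ce^{-R}$, which gives (E). The trapped set $\{\tau=\dot\tau=0\}$ is a copy of $S^*M$, and (Q) is a case of \cite{WZ,NZ2}.

Thus \eqref{restr} holds for every $p\ne p_c$, whatever $M$ may be. If $M$ is a round sphere and $n\ge2$, all trapped geodesics are closed and have conjugate points.

Now let $n=1$, and modify $\cosh\tau$ near $0$ so that its minimum becomes degenerate. Then $\Phi_\gamma$ grows only linearly along the neck, so $\cN(R)\ge ce^R$. By \eqref{Nbound} below, \eqref{restr} fails for $p$ close to $2$.

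\section{The geometry and analysis of asymptotically hyperbolic manifolds}\label{sec:prelim}

\subsection{Notation}
Throughout, $\lambda$ is large, $h=\lambda^{-1}$, $q=p'$, $\theta=\frac12-\frac1q$, and $\|\cdot\|$ is an $L^2$ norm. We put
$$H=\frac{\Delta-n^2/4-\lambda^2}{2\lambda},\qquad \Pi_{\lambda,\delta}=1_{[\lambda,\lambda+\delta]}(P),\qquad L=\lfloor c_0\log\lambda\rfloor,$$
where $c_0>0$ is small and depends only on $X$. We fix a smooth nondecreasing $\chi:\RR\to[0,1]$ with $\chi^{-1}(0)=(-\infty,1]$ and $\chi^{-1}(1)=[2,\infty)$. Constants are independent of $q$ unless it appears as a subscript. Since $X$ has bounded geometry, all local constructions below are uniform over $X$.

\subsection{The end}
Near infinity let $r=-\log x$. Write the volume element as $\rho^2\,dr\,dy$, where $dy$ is the volume element of $g_0(0)$, so that $\rho\asymp e^{nr/2}$. With $\Lambda^2=1+\Delta_{g_0(0)}$ we have
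\begin{equation}\label{conj}
\rho\,(\Delta-n^2/4)\,\rho^{-1}=-\partial_r^2+\mathsf A(r)+V,\qquad \mathsf A(r)=e^{-2r}\Lambda^2+e^{-3r}\mathsf B(r).
\end{equation}
Here $V=O(e^{-r})$ is real, and $\mathsf B(r)$ is a symmetric second order differential operator on $\partial X$ whose coefficients are bounded with all their derivatives.

After adding a constant to $r$, we may assume that on $\{r\ge0\}$
$$-\mathsf A'\ge\mathsf A\ge0,\qquad \operatorname{Hess}r\ge\tfrac12(g-dr^2),$$
and the sectional curvatures are at most $-1/4$. Extend $r$ to be negative elsewhere, and put $X_R=\{r\le R\}$. Along a unit speed geodesic in $\{r\ge0\}$ we have $\ddot r\ge\frac12(1-\dot r^2)$. Hence
\begin{equation}\label{convex}
r(0)\ge0,\ \dot r(0)\ge0\ \Longrightarrow\ \dot r\text{ is nondecreasing and }\dot r(t)\ge\tanh(t/2)\text{ for }t\ge0.
\end{equation}

\subsection{Spectral projections}
The kernel of $dE_P(\lambda)$ is continuous in $\lambda>0$ \cite{MM,Ma}. By the $TT^*$ argument,
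\begin{equation}\label{TT}
\begin{gathered}
\|dE_P(\lambda)\|_{p\to q}\le\limsup_{\delta\to0}\delta^{-1}\|\Pi_{\lambda,\delta}\|_{2\to q}^2,\\
\|\Pi_{\lambda,\delta}\|_{2\to q}^2\le\int_\lambda^{\lambda+\delta}\|dE_P(\tau)\|_{p\to q}\,d\tau.
\end{gathered}
\end{equation}

Fix a small $\epsilon_0>0$ and a Schwartz function $\sigma$ with $\sigma(0)=1$ and $\operatorname{supp}\hat\sigma\subset(\epsilon_0/2,\epsilon_0)$. We use Sogge's parametrix \cite[Lemma 5.1.3]{So}; see \cite{AGL,HSTZ} for bounded geometry. It says that $\sigma(\lambda-\sqrt\Delta)=S+O(h^\infty)$ as a map $L^2\to L^2\cap L^\infty$, where
\begin{equation}\label{S}
S(z,z')=h^{-n/2}e^{id(z,z')/h}a(z,z';h),
\end{equation}
and $a$ is bounded in $C^\infty$ and supported where $\epsilon_0/4\le d(z,z')\le2\epsilon_0$. Moreover,
\begin{equation}\label{sogge}
\|S\|_{2\to q}+\|\Pi_{\lambda,1}\|_{2\to q}\le C\lambda^{\mu(q)},\qquad 2\le q\le\infty.
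\end{equation}

\begin{lemma}\label{lem:quasi}
Let $\ell,A\ge1$, and suppose that $\|\Pi_{\tau,1/\ell}\|_{2\to q}\le A\lambda^{\mu(q)}\ell^{-1/2}$ for all $\tau\in[\lambda/2,2\lambda]$. Then
$$\|e^{-h^2\Delta}f\|_q\le CA\lambda^{\mu(q)}\big(\ell^{-1/2}\|f\|+\ell^{1/2}\|Hf\|\big).$$
\end{lemma}

\begin{proof}
Split the part of $f$ with $P\in[\lambda/2,2\lambda]$ into components $f_k$ with $\ell(P-\lambda)\in[k,k+1)$. By Cauchy--Schwarz, $\sum\|f_k\|\le C(\|f\|+\ell\|Hf\|)$, and we apply the hypothesis to each $e^{-h^2\Delta}f_k$. The rest of $f$ has norm at most $Ch\|Hf\|$, and $\|e^{-h^2\Delta}\|_{2\to q}\le C\lambda^{(n+1)\theta}\le C\lambda^{\mu(q)+1/2}$.
\end{proof}

\section{Truncation at infinity}\label{sec:trunc}

Let $0<\delta\le1/\log\lambda$, and let
\begin{equation}\label{u}
u\in\Ran\Pi_{\lambda,\delta},\qquad \|u\|=\delta^{-1/2},\qquad T=\max\big\{\log\lambda,\ \|u\|_{L^2(X_2)}^2\big\}.
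\end{equation}
Note that $\|Hu\|\le2\delta^{1/2}$ and $\delta\le1/T$. The following proposition requires no hypothesis on the flow. Its first step is an energy estimate of the kind used by Cardoso and Vodev \cite{CV}.

\begin{proposition}\label{prop:trunc}
We can write $u=v+w$, where $w=0$ on $X_2$ and
$$\|v\|^2\le CT,\qquad \|Hv\|^2\le C/T,\qquad \|w\|_q\le C\theta^{-1/2}\quad(2<q\le\infty).$$
\end{proposition}

\begin{proof}
\emph{Step 1: growth of the mass.} On the end put $U=\rho u$ and $f=2\lambda\rho Hu$. Then $(-\partial_r^2+\mathsf A+V-\lambda^2)U=f$. Writing $|\cdot|$ for the norm of $L^2(\partial X)$, we have
$$\int|f|^2dr\le C\lambda^2/T,\qquad \int|f|\,\big(|U'|+|U|\big)\,dr\le C\lambda^2.$$
Let $\cE=|U'|^2+\lambda^2|U|^2$ and $F=\cE-\ang{\mathsf AU,U}$. Then $F$ is integrable, and
$$F'=-\ang{\mathsf A'U,U}+2\Re\ang{VU-f,U'}.$$
Integrating from $r$ to $\infty$ gives
\begin{equation}\label{F}
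F(r)+\int_r^\infty\ang{\mathsf AU,U}\le C\lambda^2+Ch\int_r^\infty e^{-r'}\cE(r')\,dr'.
\end{equation}
By the interior elliptic estimate, the integral of $\cE+\ang{\mathsf AU,U}$ over $[1,3/2]$ is at most $C\lambda^2T$. So $-F\le C\lambda^2T$ at some point of this interval. Put $m=\int_1^\infty re^{-r}\cE\,dr<\infty$. Using \eqref{F} at that point, we get
$$\int_1^\infty\ang{\mathsf AU,U}\le C(\lambda^2T+hm).$$
Adding the bound for $\int_1^RF$ given by \eqref{F}, we find that $\int_1^R\cE\le C(\lambda^2(R+T)+hm)$ for all $R$. This implies $m\le C(\lambda^2T+hm)$, hence $m\le C\lambda^2T$. Therefore
\begin{equation}\label{mass}
\int_1^R\cE\,dr\le C\lambda^2(R+T).
\end{equation}
We combine this with the elliptic estimate on unit shells. As $T\ge\log\lambda$, we obtain
\begin{equation}\label{tail}
\int_{10T}^\infty e^{-r}\big(\cE+|e^{-2r}\Lambda^2U|^2\big)\,dr\le Ce^{-T}.
\end{equation}

\emph{Step 2: separation of variables.} Put $\tilde U=\chi(r/10T)U$ and
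$$G=(-\partial_r^2+e^{-2r}\Lambda^2-\lambda^2)\tilde U=\chi(r/10T)f+[-\partial_r^2,\chi(r/10T)]U-(e^{-3r}\mathsf B+V)\tilde U.$$
The commutator is supported in $r\le20T$, and by \eqref{mass} its squared norm is at most $C\lambda^2/T$. The last term has norm at most $Ce^{-r}|(1+e^{-2r}\Lambda^2)\tilde U|$ for each $r$, so it is controlled by \eqref{tail}. Thus
\begin{equation}\label{G}
\int|G|^2dr\le C\lambda^2/T,\qquad \int|G|\,|\tilde U'|\,dr\le C\lambda^2.
\end{equation}

Expand $\tilde U=\sum U_j(r)\psi_j$ and $G=\sum G_j(r)\psi_j$ in an orthonormal basis with $\Lambda\psi_j=e^{r_j}\psi_j$, $r_j\ge0$. Let $a_j^2=\lambda^{-2}\int|G_jU_j'|\,dr$, so that $\sum a_j^2\le C$. The function
$$F_j=|U_j'|^2+(\lambda^2-e^{2(r_j-r)})|U_j|^2$$
is integrable on $\RR$ and satisfies $F_j'=2e^{2(r_j-r)}|U_j|^2-2\Re G_j\overline{U_j'}$. Hence
$$F_j\le2\lambda^2a_j^2,\qquad \int e^{2(r_j-r)}|U_j|^2dr\le\lambda^2a_j^2.$$
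Treating the ranges $r\ge r_j$, $r_j-T\le r\le r_j$ and $r\le r_j-T$ in turn, we deduce
\begin{equation}\label{modes}
|U_j|+h|U_j'|\le Ca_j\quad\text{for }r\ge r_j,\qquad \int_{-\infty}^{r_j}|U_j|^2dr\le CTa_j^2.
\end{equation}

\emph{Step 3: the decomposition.} Define
$$W=\sum_j\chi\Big(\frac{r-r_j}T\Big)U_j\psi_j,\qquad w=\rho^{-1}W,\qquad v=u-w.$$
Then $v=(1-\chi(r/10T))u+\rho^{-1}(\tilde U-W)$. The first term obeys the bounds claimed for $v$, by \eqref{mass}. For the second, \eqref{modes} gives $\|\tilde U-W\|^2\le CT$, and \eqref{G} and \eqref{modes} give
$$\big\|(-\partial_r^2+e^{-2r}\Lambda^2-\lambda^2)(\tilde U-W)\big\|^2\le C\lambda^2/T.$$
Each coefficient of $\tilde U-W$ is dominated by the corresponding coefficient of $\tilde U$. So $(e^{-3r}\mathsf B+V)(\tilde U-W)$ is again controlled by \eqref{tail}. This proves the bounds for $v$.

To estimate $w$, let $\beta_k^2$ be the sum of $a_j^2$ over those $j$ with $k\le\theta r_j<k+1$. On the span of these $\psi_j$, Bernstein's inequality reads $\|\cdot\|_{L^q(\partial X)}\le Ce^{nk}|\cdot|$. Only modes with $r_j\le r$ occur in $W(r)$. So for $k'\le\theta r<k'+1$, \eqref{modes} gives
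$$e^{-n\theta r}\|W(r)\|_{L^q(\partial X)}\le C\sum_{k\le k'}e^{-n(k'-k)}\beta_k.$$
The $L^q(dr)$ norm of the left side is comparable to $\|w\|_q$. By Young's inequality, $\|w\|_q\le C\theta^{-1/q}\|\beta\|_{\ell^q}\le C\theta^{-1/2}$.
\end{proof}

\section{Microlocalization by escape time}\label{sec:escape}

We keep $u,v,T$ from Section~\ref{sec:trunc}. The use of escape functions in this section is close to that of Datchev and Vasy \cite{DV2}.

Let $\cX$ generate $\varphi_t$. Let $\mathcal S$ be the class of real functions on $S^*X$ whose derivatives of order $k$ are $O(h^{-k/10})$ for all $k\ge0$. If $c_0$ is small and $b$ is bounded with all its derivatives, then the functions $b\circ\varphi_t$, $|t|\le L$, form a bounded subset of $\mathcal S$. For $b\in\mathcal S$, let $\Op(b)$ be the semiclassical quantization of its homogeneous extension, cut off near $S^*X$, with kernel supported within distance $1$ of the diagonal \cite[Chapters 4 and 14]{Zw}. Put
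$$\fm(b)=\Re\ang{\Op(b)v,v}.$$
Since $\|(h^2\Delta-1)v\|\le ChT^{1/2}$, ellipticity shows that only the values of symbols on $S^*X$ matter. We use the product formula, the sharp G\aa rding inequality, and the expansion of $[H,\Op(b)]$ together with $\|v\|\|Hv\|\le C$. They give, modulo $O(h^{3/4}T)$,
\begin{equation}\label{calc}
\begin{gathered}
\|\Op(b)v\|^2=\fm(b^2),\qquad \fm(b)\ge0\ \text{ if }b\ge0,\\
|\fm(\cX b)|\le C,\qquad \|H\Op(b)v\|^2\le C\fm\big((\cX b)^2\big)+C/T.
\end{gathered}
\end{equation}
In the second line both $b$ and $\cX b$ are assumed to be bounded in $\mathcal S$.

Regard $\dot r=\cX r$ as a function on $S^*X$, and define
$$\vartheta_\pm=\chi(r-2)\chi(\pm4\dot r),\qquad \vartheta=\vartheta_+-\vartheta_-,\qquad e_k=\vartheta\circ\varphi_k-\vartheta\circ\varphi_{-k}.$$
By \eqref{convex}, $\vartheta_+$ is nondecreasing and $\vartheta_-$ is nonincreasing along the flow. So $0\le e_k\le2$, and $e_k$ is nondecreasing in $k$. Since $e_k=\cX\int_{-k}^k\vartheta\circ\varphi_t\,dt$, \eqref{calc} gives
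\begin{equation}\label{ek}
\fm(e_k)\le Ck+O(h^{1/2}T),\qquad 0\le k\le L.
\end{equation}

\begin{lemma}\label{lem:T}
Suppose that $\|f\|\le Q\|Hf\|$ for all smooth $f$ supported in $X_{10}$, where $\log\lambda\le Q\le\lambda^{1/8}$. Then $T\le CQ^2/\log\lambda$.
\end{lemma}

\begin{proof}
Let
$$b=(1-\chi(r-3))\,b_+b_-,\qquad b_\pm=1-\frac1L\int_0^L\vartheta_\pm\circ\varphi_{\pm t}\,dt.$$
By monotonicity, $|\cX b_\pm|\le e_L/L$. The derivative of the first factor of $b$ is supported in $4\le r\le5$. There $b_+b_-=0$ if $|\dot r|\ge1/2$, while if $|\dot r|<1/2$ then \eqref{convex} gives $b_+b_-\le2/L$ and $e_L\ge1$. Thus $|\cX b|\le Ce_L/L$.

On $X_3$ we have $\vartheta_\pm=0$, so $1-b\le\vartheta_+\circ\varphi_L+\vartheta_-\circ\varphi_{-L}\le e_L$. Therefore
$$(1-\chi(r-1))^2\le2b^2+4e_L.$$
We apply the hypothesis to $\Op(b)v$, and use \eqref{calc} and \eqref{ek}. Modulo $O(Q^2h^{1/2}T)$, this gives
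$$\|u\|_{L^2(X_2)}^2\le2\|\Op(b)v\|^2+CL\le CQ^2\big(L^{-2}\fm(e_L)+T^{-1}\big)+CL\le CQ^2/L.$$
The error is $O(h^{1/4}T)$ and can be absorbed.
\end{proof}

\begin{lemma}\label{lem:fibre}
Under {\rm(E)} there are $C,\kappa>0$ such that the set $\{e_k<1\}$ meets each fibre $S_z^*X$ in a set of measure at most $Ce^{-\kappa k}$.
\end{lemma}

\begin{proof}
Consider a geodesic with $e_k<1$ at time $0$. If $\vartheta=1$ at time $k$, then $\vartheta>0$ at time $-k$, and \eqref{convex} gives $1-\dot r(0)\le2e^{-k}$. Such directions have measure $O(e^{-nk/2})$. The same holds if $\vartheta=-1$ at time $-k$.

Otherwise $|\vartheta|<1$ throughout $[-k,k]$. By \eqref{convex} and its time reversal, a geodesic at a point with $r\ge4$ reaches $|\vartheta|=1$ within time $2$, forward or backward. So our geodesic stays in $X_4$ for $|t|\le k-2$, and (E) applies.
\end{proof}

\section{Gaussian beams}\label{sec:beams}

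Let $(s,y)$ be Fermi coordinates along a unit speed geodesic $\gamma$. A \emph{beam} on $\gamma$ is a function
$$\phi=h^{-n/4}e^{is/h}\,\chi_0(y)\,b(s,y/\sqrt h).$$
Here $\chi_0$ is a fixed cutoff to $|y|\le\epsilon_0$, equal to $1$ near $0$. The profile $b(s,Y)$ is supported in $|s|\le2\epsilon_0$ and lies in a fixed bounded set of Schwartz functions. In particular $\|\phi\|\le C$ and $\|\phi\|_1\le Ch^{n/4}$.

Write the Jacobi equation as $\cJ''+\mathsf R(s)\cJ=0$. Let $\cU(s,s')$ be the unitary propagator on $L^2(\RR^n)$ of
$$i\partial_s=\tfrac12\big(-\Delta_Y+\ang{\mathsf R(s)Y,Y}\big).$$
Let $\phi_t$ be given by the same formula as $\phi$, but with profile
$$b_t(s)=\cU(s,s-t)\,b(s-t),$$
which is supported in $|s-t|\le2\epsilon_0$. The first part of the next lemma is the usual Gaussian beam construction \cite{Ra}.

\begin{lemma}\label{lem:beam}
Let $\phi$ be a beam on $\gamma$, and let $|t|\le L$. Then
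$$\|e^{-itH}\phi-\phi_t\|\le Ch^{1/4},\qquad \big\|\,|Y|\,b_t\big\|\le C\|\Phi_\gamma(t)\|.$$
If $\phi'$ is a beam on any geodesic, and $\alpha=1/(2n+2)$, then
\begin{equation}\label{overlap}
|\ang{e^{-itH}\phi,\phi'}|\le C\|\Phi_\gamma(t)\|^{-\alpha}.
\end{equation}
\end{lemma}

\begin{proof}
Conjugation by $\cU$ transforms linear forms in $(Y,D_Y)$ by the Jacobi flow. This gives the bound for $|Y|b_t$. It also shows that each Schwartz seminorm of $b_t$ is $O(e^{C|t|})$.

In Fermi coordinates $g^{ss}=1+\ang{\mathsf Ry,y}+O(|y|^3)$, and the other coefficients are Euclidean up to $O(|y|^2)$. Hence, with $Y=y/\sqrt h$,
$$e^{-is/h}He^{is/h}=D_s+\tfrac12\big(-\Delta_Y+\ang{\mathsf RY,Y}\big)+\sqrt h\,\mathsf E,$$
where $\mathsf E$ is a second order operator in $(s,Y)$ with coefficients polynomially bounded in $Y$. Therefore $\|(D_t+H)\phi_t\|\le C\sqrt h\,e^{C|t|}$. For small $c_0$, Duhamel's formula gives the first claim.

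We turn to \eqref{overlap}. Let $A,B$ be the matrix solutions of the Jacobi equation with data $(I,0)$ and $(0,I)$ at $s=0$. The evolution of $e^{-|Y|^2/2}$ under $\cU(s,0)$ is a Gaussian of height $|\det(A+iB)|^{-1/2}$. Now $b_t(s)$ is the image under $\cU(s,0)$ of a uniformly Schwartz function. That function is an integrable superposition of phase space translates of $e^{-|Y|^2/2}$. Since $AB^T$ is symmetric, we obtain
\begin{equation}\label{sup}
\|b_t(s)\|_\infty\le C\det(AA^T+BB^T)^{-1/4}\le C|\det\cJ(s)|^{-1/2}
\end{equation}
for every real Jacobi matrix $\cJ$ whose data at $0$ form an orthonormal $n$-frame in $\RR^{2n}$.

By the singular value decomposition of the symplectic matrix $\Phi_\gamma(t)$, we can choose $\cJ$ such that
$$\cJ(t)=P_0\Sigma,\qquad \cJ'(t)=Q_0\Sigma,\qquad \det\Sigma\ge\|\Phi_\gamma(t)\|,$$
where $(P_0,Q_0)$ is an orthonormal Lagrangian frame. Let $A_t,B_t$ be the fundamental solutions based at $t$, and let $M=A_t^{-1}B_t$. Then
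$$\cJ(s)=A_t(s)\big(P_0+M(s)Q_0\big)\Sigma.$$
The matrix $M$ is symmetric and vanishes at $t$. For $|s-t|\le2\epsilon_0$ we have $|\det A_t|\asymp1$ and $\frac12\le M'=(A_t^TA_t)^{-1}\le2$.

Suppose first that $Q_0$ is invertible. Let $\nu_i(s)$ be the ordered eigenvalues of the symmetric matrix $P_0Q_0^{-1}+M(s)$. They increase at rates between $\frac12$ and $2$, and
$$|\det(P_0+M(s)Q_0)|=\prod_i\frac{|\nu_i(s)|}{(1+\nu_i(t)^2)^{1/2}}.$$
For $0<\eta\le1$, this is at least $c\eta^n$ outside a set of $s$ of measure $C\eta$. By approximation, the same is true for singular $Q_0$.

On the exceptional set we pair $\phi_t$ and $\phi'$ in $L^2$. Elsewhere we pair \eqref{sup} with $\|\phi'\|_1$. This gives
$$|\ang{\phi_t,\phi'}|\le C\eta^{1/2}+C\big(\eta^n\|\Phi_\gamma(t)\|\big)^{-1/2}.$$
Take $\eta=\|\Phi_\gamma(t)\|^{-1/(n+1)}$. Finally, $h^{1/4}\le\|\Phi_\gamma(t)\|^{-\alpha}$ for small $c_0$.
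\end{proof}

We call a family of beams \emph{Bessel} if $\|\sum c_j\phi_j\|\le C\|c\|_{\ell^2}$ for all $c$, with a fixed constant $C$.

\begin{proposition}\label{prop:key}
Suppose that $\cN(R)=e^{o(R)}$. If $\phi_1,\dots,\phi_N$ belong to a Bessel family and $f\in\Ran\Pi_{\lambda,1/\log\lambda}$, then
$$\sum_{j=1}^N|\ang{f,\phi_j}|^2\le\frac CL\,\cN(C\log2N)\,\|f\|^2.$$
\end{proposition}

\begin{proof}
By duality it suffices to estimate $\|\Pi_{\lambda,1/\log\lambda}F\|^2$ for $F=\sum c_j\phi_j$ with $\|c\|_{\ell^2}=1$. The Fej\'er kernel is nonnegative, and $|H|\le1/L$ on the range of this projection. Hence
$$\|\Pi_{\lambda,1/\log\lambda}F\|^2\le\frac CL\int_{-L}^L|\ang{e^{-itH}F,F}|\,dt.$$
Let $\gamma_j$ be the geodesic of $\phi_j$, and put
$$R=2\alpha^{-1}\log2N,\qquad I_j=\{t:\|\Phi_{\gamma_j}(t)\|\le e^R\},\qquad F_t=\sum_{j:\,t\in I_j}c_j\phi_j.$$
By the Bessel property,
$$\int|\ang{e^{-itH}F_t,F_{-t}}|\,dt\le\int\|F_t\|^2dt\le C\sum_j|c_j|^2|I_j|\le C\cN(R).$$

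The difference $\ang{e^{-itH}F,F}-\ang{e^{-itH}F_t,F_{-t}}$ is the sum of the terms $c_j\bar c_k\ang{e^{-itH}\phi_j,\phi_k}$ for which $t\notin I_j$ or $-t\notin I_k$. In the first case we apply \eqref{overlap} to $\phi_j$. In the second we apply it to $\phi_k$, at time $-t$. Now
$$\int_{\RR\setminus I_j}\|\Phi_{\gamma_j}(t)\|^{-\alpha}dt\le\sum_{m\ge0}\cN(R+m+1)e^{-\alpha(R+m)}\le Ce^{-\alpha R/2}\le C/N,$$
and $\sum_{j,k}|c_jc_k|\le N$. So these terms contribute $O(1)$.
\end{proof}

\section{Wave packet decomposition}\label{sec:packets}

\subsection{Oscillatory integrals}
Consider
$$\cT f(z)=h^{-n/2}\int_{\RR^n}e^{i\Psi(z,\xi)/h}a(z,\xi)f(\xi)\,d\xi,\qquad z\in\RR^{n+1}.$$
We assume that $\partial_z\partial_\xi\Psi$ has rank $n$, that the hypersurfaces $\xi\mapsto\partial_z\Psi(z,\xi)$ have definite second fundamental form, and that $a$ has small support. Choose coordinates $z=(s,x)$ with $\det\partial_x\partial_\xi\Psi\ne0$. For each $\xi_0$ we may then use $s$ and $y=\partial_\xi\Psi(z,\xi_0)$ as coordinates, and in them $\partial_s\partial_\xi^2\Psi$ is definite.

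We need the following known estimates.
\begin{itemize}
\item (H\"ormander, Stein; see \cite[Chapter 2]{So}.) For $2\le q\le q_c$ we have $\|\cT\|_{2\to q}\le Ch^{-\mu(q)}$. For $q=2$ only the rank condition is needed.
\item (Lee \cite[Theorem 1.1]{Lee}; H\"ormander \cite{Ho} if $n=1$.) Let $q_1=2(n+3)/(n+1)$. Suppose that $\Psi$ is a small smooth perturbation of $y\cdot\xi+\frac12\ang{M(s)\xi,\xi}$ with $M'$ definite, that $a$ is supported in a fixed compact set, and that the supports of $f_1,f_2$ are at distance at least $1/2$. Then
$$\|\cT f_1\,\cT f_2\|_{q_1/2}\le C_\epsilon h^{-n+2(n+1)/q_1-\epsilon}\|f_1\|\|f_2\|.$$
\end{itemize}
The constants are uniform over families of phases and amplitudes that are bounded in $C^\infty$ and satisfy the hypotheses uniformly. This is the form in which Lee's theorem is applied in \cite[Section 3]{Lee} and \cite[Section 3]{BS}. Since $q_1<q_c$, the last bound is at most
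\begin{equation}\label{lee}
Ch^{-2\mu(q_1)+\gamma_0}\|f_1\|\|f_2\|\qquad\text{for some }\gamma_0>0.
\end{equation}

Choose a real $\psi\in C_c^\infty((-1,1)^n)$ with $\sum_k\psi(\cdot-k)^2=(2\pi)^{-n}$. The functions
$$g_j(\xi)=h^{-n/4}\psi(\xi/\sqrt h-k)\,e^{-il\cdot\xi/\sqrt h},\qquad j=(k,l)\in\ZZ^n\times\ZZ^n,$$
form a Parseval frame of $L^2(\RR^n)$. Taylor expansion of $\Psi$ about $\xi_k=\sqrt hk$ gives
\begin{equation}\label{packet}
\cT g_j(z)=h^{-n/4}e^{i\Psi(z,\xi_k)/h}\beta_j\big(z,v_j(z)\big),\qquad v_j(z)=\partial_\xi\Psi(z,\xi_k)/\sqrt h-l,
\end{equation}
where $\beta_j(z,v)$ is smooth in $z$ and Schwartz in $v$, with uniform bounds.

\begin{lemma}\label{lem:synth}
There is $a_0>0$ such that, for $2\le q\le q_c$ and $\nu=2+a_0(q-2)(q_c-q)$,
$$\Big\|\cT\sum c_jg_j\Big\|_q\le Ch^{-\mu(q)}\|c\|_{\ell^\nu}.$$
\end{lemma}

\begin{proof}
Let $\mu_1=\mu(q_1)$. It suffices to prove that, for some $a_1>0$,
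\begin{equation}\label{inverse}
\Big\|\cT\sum c_jg_j\Big\|_{q_1}\le Ch^{-\mu_1}\|c\|_{\ell^2}^{1-a_1}\|c\|_{\ell^\infty}^{a_1}.
\end{equation}
Indeed, splitting $c$ according to the dyadic size of its entries then gives a bound $\ell^{\nu_1}\to L^{q_1}$ for some $\nu_1>2$. We interpolate this with the bounds $\ell^2\to L^2$ and $\ell^2\to L^{q_c}$.

Let $\|c\|_{\ell^2}=1$, and discard the $g_j$ whose supports miss that of the amplitude. For a dyadic cube $\tau\subset\ZZ^n$, let $c_\tau$ be the restriction of $c$ to $k\in\tau$, and let $f_\tau=\sum_{k\in\tau}c_jg_j$. Put $\omega_j=(1+|v_j|)^{-10n}$ on the $z$-support of $a$. By \eqref{packet} and Cauchy--Schwarz, if $\tau$ has side $D$ then
\begin{equation}\label{sq}
|\cT f_\tau|^2\le CD^nh^{-n/2}\sum_{k\in\tau}|c_j|^2\omega_j.
\end{equation}
Fix a dyadic $D\ge8$. A Whitney decomposition writes $(\cT\sum c_jg_j)^2$ as a sum of products $\cT f_\tau\,\cT f_{\tau'}$ of two kinds. In the \emph{near} products, $\tau$ and $\tau'$ are equal or adjacent cubes of side $D$. In the \emph{far} products, they are cubes of a side $D'\ge D$ that do not touch, while their parents do.

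\emph{Far products.} Put $\kappa=D'\sqrt h$, which is small because $a$ has small support. Let $\xi_0\in\sqrt h\,\tau$, and use the coordinates $(s,y)$ attached to $\xi_0$. Partition the $z$-space into tubes $|y-y_0|_\infty\le\kappa/2$, with $y_0\in\kappa\ZZ^n$.

On each tube we keep only the packets with $|\sqrt hl-y_0|\le C\kappa$. The others have $|v_j|\ge D'$ there. So they satisfy \eqref{sq} with an extra factor $O(D'^{-\infty})$, and their total contribution to $\cT f_\tau$ has $L^{q_1}$ norm $O(D'^{-\infty})h^{-\mu_1}\|c_\tau\|$. The same applies to $\tau'$.

On the tube, substitute $\xi=\xi_0+\kappa\eta$ and $y=y_0+\kappa y'$. Then
\begin{gather*}
\Psi=\Psi(z,\xi_0)+\kappa y_0\cdot\eta+\kappa^2\tilde\Psi,\\
\tilde\Psi=y'\cdot\eta+\tfrac12\ang{\partial_\xi^2\Psi(s,y_0,\xi_0)\eta,\eta}+O_{C^\infty}(\kappa).
\end{gather*}
Up to unimodular factors and an $L^2$-isometric dilation, $\cT$ becomes $\kappa^{-n/2}$ times an operator of the same type with phase $\tilde\Psi$ and parameter $h'=h/\kappa^2=D'^{-2}$. We apply \eqref{lee}, noting that
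$$\kappa^{-n+2n/q_1}h'^{-2\mu_1}=h^{-2\mu_1}.$$
Each packet is kept on only $O(1)$ tubes. Summing over the tubes by Cauchy--Schwarz, we get
$$\|\cT f_\tau\,\cT f_{\tau'}\|_{q_1/2}\le Ch^{-2\mu_1}D'^{-2\gamma_0}\|c_\tau\|\|c_{\tau'}\|.$$
Each $\tau$ has $O(1)$ partners $\tau'$. Hence all the far products together contribute at most $Ch^{-2\mu_1}D^{-2\gamma_0}$ in $L^{q_1/2}$.

\emph{Near products.} By \eqref{sq} their sum is at most $CD^nZ$, where $Z=h^{-n/2}\sum|c_j|^2\omega_j$. Clearly $\|Z\|_1\le C$. We claim that
\begin{equation}\label{tubes}
\int\omega_j\omega_{j'}\,dz\le Ch^{n/2}(1+|j-j'|)^{-1}.
\end{equation}
If $|l-l'|\ge C|k-k'|$, then $|v_j-v_{j'}|\ge|l-l'|/2$, and the claim follows. Otherwise use the coordinates $(s,y)$ attached to $\xi_k$. Then $\omega_j$ depends only on $y$, and $|\partial_s\ang{v_{j'},k'-k}|\ge c|k-k'|^2$. Integrating first in $s$ gives \eqref{tubes}.

Splitting the sum at $|j-j'|=\|c\|_\infty^{-2/(2n+1)}$, we deduce that
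$$\|Z\|_2^2\le Ch^{-n/2}\|c\|_\infty^{2/(2n+1)}.$$
Since $1<q_1/2\le2$, H\"older's inequality gives $\|Z\|_{q_1/2}\le Ch^{-2\mu_1}\|c\|_\infty^{a_2}$ for some $a_2>0$.

Altogether, the square of the left side of \eqref{inverse} is at most $Ch^{-2\mu_1}(D^{-2\gamma_0}+D^n\|c\|_\infty^{a_2})$. Taking $D$ comparable to a small negative power of $\|c\|_\infty$ proves \eqref{inverse}.
\end{proof}

\subsection{Spectral clusters}
We decrease $a_0$ if necessary, so that $\nu\le q$.

\begin{proposition}\label{prop:packets}
For each $f\in\Ran\Pi_{\lambda,1/\log\lambda}$ there is $f'$ in the same space, with $\|f'\|\le C\|f\|$, such that for $2\le q\le q_c$
$$\|f\|_q\le C\lambda^{\mu(q)}\sup_{\{\phi_j\}}\big\|(\ang{f',\phi_j})_j\big\|_{\ell^\nu}+O(h^\infty)\|f\|.$$
The supremum is taken over Bessel families of beams.
\end{proposition}

\begin{proof}
Define $f'$ by $f=|\sigma|^2(\lambda-\sqrt\Delta)f'$. Up to a negligible error, $f=SF$ with $F=S^*f'$. Write $S=\sum S_m$, where the kernel of $S_m$ is supported in a product $B_m\times B_m'$ of balls of radius much smaller than $\epsilon_0$, each family of balls having bounded overlap. The errors called negligible below are $O(h^\infty)$ times the norm of $f'$ near $B_m$, so they can be summed over $m$.

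On $B_m'$ use polar coordinates $(\varrho,\xi)$ about the centre of $B_m$. Then
$$S_mF=\int\cT_{m,\varrho}F(\varrho,\cdot)\,d\varrho,$$
where $\cT_{m,\varrho}$ has phase $\Psi(z,\xi)=d(z,(\varrho,\xi))$. The covectors $\partial_z\Psi$ parametrize an open subset of the unit sphere of $T_z^*X$, so Lemma~\ref{lem:synth} applies.

Fix $\varrho$, and expand $F(\varrho,\cdot)$ in those $g_j$ whose supports meet that of the amplitude. The coefficient of $g_j$ is $\ang{f',\Theta_mg_j}$, where
$$\Theta_mG(z)=\int S(z,(\varrho,\xi))\,G(\xi)\,d\xi.$$
Formula \eqref{packet} holds for $\Theta_m$ as well.

We measure covectors in $\xi$ with the metric of the sphere of radius $\varrho$. By the Gauss lemma, $|\partial_\xi\Psi|\le1/8$ on $B_m\times B_m'$. So by \eqref{packet}, the terms with $|\sqrt hl|>1/4$ contribute negligibly to $\cT_{m,\varrho}F$. For the other terms we may, again by \eqref{packet}, insert in $\Theta_m$ a smooth cutoff to $|\partial_\xi\Psi|\le1/2$. The resulting operator splits as $\Theta_m^++\Theta_m^-$ according to the sign of $\partial_\varrho d$.

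On the supports of $\Theta_m^\pm$, the geodesic from $(\varrho,\xi)$ to $z$ is transverse to the sphere. Thus the rank condition holds, and $\Theta_m^\pm$ is bounded on $L^2$. By bounded overlap, each of the two families $\{\Theta_m^\pm g_j\}_{m,j}$ satisfies the Bessel inequality.

These functions are beams, up to negligible errors. Indeed, on either side of the sphere the zero set of $v_j$ is a geodesic issuing from $(\varrho,\xi_k)$. In Fermi coordinates along it,
$$\Psi(z,\xi_k)=s+O(|y|^2),\qquad v_j=G(s,y)\,y/\sqrt h,$$
with $G$ smooth and invertible for small $y$. Substituting in \eqref{packet} gives a profile that is uniformly Schwartz in $y/\sqrt h$.

We now apply Lemma~\ref{lem:synth} to each $\cT_{m,\varrho}$, sum over $m$ using bounded overlap and $\nu\le q$, and integrate in $\varrho$.
\end{proof}

\section{Restriction theorem at high energy}\label{sec:suff}

The operator $e^{-h^2\Delta}$ is a contraction on $L^q$ and has a uniformly bounded inverse on $\Ran\Pi_{\lambda,\delta}$. So by \eqref{TT} and Proposition~\ref{prop:trunc},
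\begin{equation}\label{reduce}
\|dE_P(\lambda)\|_{p\to q}\le C\theta^{-1}+C\sup\|e^{-h^2\Delta}v\|_q^2,
\end{equation}
where the supremum is over all $\delta$ and $u$ as in \eqref{u}.

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
By \eqref{TT}, \eqref{restr} implies \eqref{window}. Conversely, (Q) and Lemma~\ref{lem:T} give $T\asymp\log\lambda$. If \eqref{window} holds, then Lemma~\ref{lem:quasi} with $\ell=\log\lambda$ gives $\|e^{-h^2\Delta}v\|_q\le CA\lambda^{\mu(q)}$. Now use \eqref{reduce}.
\end{proof}

\begin{proof}[Proof of sufficiency in Theorems~\ref{thm:main} and \ref{thm:subexp}]
Let $2<q<q_c$, and let $f,f'$ be as in Proposition~\ref{prop:packets}. Given a Bessel family, let $c_1\ge c_2\ge\cdots$ be the numbers $L^{1/2}|\ang{f',\phi_j}|/\|f'\|$ in decreasing order. By Proposition~\ref{prop:key},
$$Nc_N^2\le\sum_{j\le N}c_j^2\le C\cN(C\log2N).$$
If $\cN(R)=e^{o(R)}$, then $c_N^2\le C_\epsilon N^{\epsilon-1}$ for all $\epsilon>0$. Since $\nu>2$, we get $\|c\|_{\ell^\nu}\le C_q$. Proposition~\ref{prop:packets} then gives \eqref{window}.

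If (J) holds, then $\sum_{j\le N}c_j^2\le C\log2N$ and $c_N^2\le CN^{-1/2}$. Summation by parts gives
$$\sum_jc_j^\nu\le C\sum_jc_j^2\,j^{-(\nu-2)/4}\le\frac C{\nu-2}.$$
So \eqref{window} holds with $A^2\le C(q-2)^{-1}(q_c-q)^{-1}$. In both cases Theorem~\ref{thm:transfer} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:super}]
Let $q>q_c$. By Lemma~\ref{lem:T}, $T=O(\lambda^\epsilon)$ for every $\epsilon>0$. The function $f=(1-\sigma(\lambda-\sqrt\Delta))v$ satisfies
$$\|f\|+\|Hf\|\le C(\|Hv\|+h\|v\|)\le C.$$
By \eqref{sogge} and Lemma~\ref{lem:quasi} with $\ell=1$, we have $\|e^{-h^2\Delta}f\|_q\le C\lambda^{\mu(q)}$. In view of \eqref{reduce}, it remains to show that $\|Sv\|_q\le C_q\lambda^{\mu(q)}$.

Put
$$b_k=\chi(4e_{k+1})-\chi(4e_k)\quad(0\le k<L),\qquad b_L=1-\chi(4e_L),\qquad d_k=1-\chi(2e_k).$$
Then $\sum b_k=1$ and $d_kb_k=b_k$. Hence
$$v=\sum_{k=0}^L\Op(d_k)\Op(b_k)v+O_{L^2}(h^{1/4}).$$
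For $k<L$ we have $0\le b_k\le4e_{k+1}$, so \eqref{calc} and \eqref{ek} give $\|\Op(b_k)v\|^2\le C(k+1)$. Also $\|\Op(b_L)v\|^2\le CT$.

The norm of $S\Op(d_k):L^2\to L^\infty$ is $\sup_z\|\Op(d_k)^*\overline{S(z,\cdot)}\|$. Up to $O(h^{1/2})$, the operator $\Op(d_k)^*$ acts on the WKB state \eqref{S} as multiplication by the value of $d_k$ on the geodesic through $z$. This value vanishes unless $e_k<1$, and $e_k\circ\varphi_s\ge e_{k-1}$ for $|s|\le1$, $k\ge1$. Using polar coordinates about $z$ and Lemma~\ref{lem:fibre}, we get
$$\|S\Op(d_k)\|_{2\to\infty}\le C\lambda^{n/2}e^{-ck}.$$
Interpolation with \eqref{sogge} at $q_c$ gives $\|S\Op(d_k)\|_{2\to q}\le C\lambda^{\mu(q)}e^{-c_qk}$ with $c_q>0$. Therefore
$$\|Sv\|_q\le C\lambda^{\mu(q)}\Big(1+\sum_{k<L}(k+1)^{1/2}e^{-c_qk}+T^{1/2}e^{-c_qL}\Big)\le C_q\lambda^{\mu(q)}.\qedhere$$
\end{proof}

\section{Necessity}\label{sec:nec}

We test the spectral measure on a single beam $\phi$, in the spirit of \cite{BBR}. Since $\|H\phi\|=O(1)$, the part of $\phi$ with $P\notin[\lambda/2,2\lambda]$ is $O(h)$. To the remaining part we apply Kato's smoothing inequality \cite{Ka}, which here is Plancherel's theorem in $t$ followed by Cauchy--Schwarz for the positive form $dE_P(\tau)$. Together with Lemma~\ref{lem:beam}, it gives
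\begin{equation}\label{kato}
\int_{-t_*}^{t_*}\|W\phi_t\|^2dt\le C\|\phi\|^2\sup_{\lambda/2\le\tau\le2\lambda}\|W\,dE_P(\tau)\,W\|_{2\to2}+o(1)\|W\|_\infty^2
\end{equation}
as $h\to0$. Here $t_*$ and the profile of $\phi$ are fixed, $W\ge0$ is any bounded function of compact support, and $C$ depends only on $X$.

Let $\gamma$ be a geodesic, and suppose that $\|\Phi_\gamma(k)\|\le e^R$ for $N$ distinct integers $k$. Take a beam on $\gamma$ with a fixed profile of norm $1$. Let $\Omega$ be the union, over these $k$, of the tubes $|s-k|\le3\epsilon_0$, $|y|\le Ce^R\sqrt h$. By the bound for $|Y|b_t$ in Lemma~\ref{lem:beam}, $\|1_\Omega\phi_t\|\ge c$ when $|t-k|\le\epsilon_0$. So for all sufficiently large $\lambda$, \eqref{kato} gives
\begin{equation}\label{Nbound}
N\le C\sup_{\lambda/2\le\tau\le2\lambda}\|1_\Omega\,dE_P(\tau)\,1_\Omega\|_{2\to2},\qquad \lambda^{n/2}|\Omega|\le CNe^{nR},
\end{equation}
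with $C$ independent of $\gamma,N,R$. The function $\log\|\Phi_\gamma(t)\|$ is uniformly Lipschitz. Hence a bound for all such $N$ is also a bound for $\cN(R-C)$.

\begin{proof}[End of the proofs of Theorems~\ref{thm:main} and \ref{thm:subexp}]
We have proved (iii)$\Rightarrow$(i). By H\"older's inequality,
\begin{equation}\label{holder}
\|1_\Omega\,dE_P(\lambda)\,1_\Omega\|_{2\to2}\le|\Omega|^{2\theta}\|dE_P(\lambda)\|_{p\to q},
\end{equation}
and $2\mu(q)=n\theta$ for $q\le q_c$. Taking $\theta=c/\log(2+\lambda^{n/2}|\Omega|)$ with $c$ small shows that (i)$\Rightarrow$(ii).

Assume (ii). Then \eqref{Nbound} gives $N\le C(R+\log2N)$, so $N\le CR$. This is (J). If $f$ is supported in a compact set $\Omega$ and $0<\eta\le1$, we split the spectrum at $|P-\lambda|=\eta$ and obtain
$$\|f\|^2\le C_\Omega\,\eta\log\lambda\,\|f\|^2+C\eta^{-2}\|Hf\|^2.$$
Taking $\eta$ to be a small multiple of $1/\log\lambda$ gives (Q).

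If \eqref{restr} holds for some $p\in(p_c,2)$, then \eqref{Nbound} and \eqref{holder} give
$$N\le C\,C_p\,(Ne^{nR})^{2\theta}.$$
If this is true for arbitrarily small $\theta$, then $\cN(R)=e^{o(R)}$.

Finally, $\|\Phi_\gamma(t)\|\le e^{C|t|}$ on every geodesic, so we may always take $N\asymp R$. With $R=1/\theta$, the last display yields $C_p\ge c/\theta$. This is the optimality statement.
\end{proof}

\begin{proposition}\label{prop:endpoint}
Let $n=1$. If \eqref{restr} holds for $p=p_c=6/5$, then there is a uniform bound on the number of points conjugate to a given point along a geodesic.
\end{proposition}

\begin{proof}
Let $t_1,\dots,t_N$ be conjugate to $0$ along $\gamma$. These times are separated by a fixed distance. Let $A,B$ be as in the proof of Lemma~\ref{lem:beam}, and fix $\kappa>0$ small, depending on $\gamma$ and $N$. The evolution under $\cU(s,0)$ of $\kappa^{-1/2}e^{-Y^2/2\kappa^2}$ is a Gaussian of width $|\kappa A+i\kappa^{-1}B|$. We have $B(t_k)=0$ and $A(t_k)B'(t_k)=1$. So this width is comparable to $\kappa_k=\kappa|A(t_k)|$ when $|s-t_k|\le\kappa_k^2$.

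Take as profile this solution times a fixed cutoff in $s$. Let $\Omega_k$ be the box $|s-t_k|\le\kappa_k^2$, $|y|\le\kappa_k\sqrt h$, and put $W=\max_k\kappa_k^{-1}1_{\Omega_k}$. The left side of \eqref{kato} is at least $cN$, while $\|W\|_3^3\le CN\sqrt h$. By H\"older's inequality and \eqref{restr},
$$\|W\,dE_P(\tau)\,W\|_{2\to2}\le C\lambda^{1/3}\|W\|_3^2\le CN^{2/3}.$$
Letting $h\to0$ gives $N\le CN^{2/3}$.
\end{proof}

\section{Hyperbolic and normally hyperbolic trapping}\label{sec:examples}

We prove Corollary~\ref{cor} by checking the three conditions.

\subsection{Condition (J)}
In case (c), Jacobi field comparison gives $\|\Phi_\gamma(t)\|\ge\cosh ct$. In the other cases, \eqref{convex} divides each geodesic into at most three intervals, each contained in $X_0$ or in $\{r\ge0\}$. We claim that for $t,t'$ in the same interval,
\begin{equation}\label{growth}
\|\Phi_\gamma(t)\Phi_\gamma(t')^{-1}\|\ge ce^{c|t-t'|}.
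\end{equation}
In $\{r\ge0\}$ this follows from the curvature bound. By compactness, a segment in $X_0$ lies in any prescribed neighbourhood of $K$, apart from initial and final portions of bounded length. If $K=\emptyset$, the segment itself has bounded length. Otherwise $E^u$ dominates its invariant complement. So near $K$ there is a cone field about $E^u$ that is preserved and uniformly expanded by $d\varphi_{t_0}$ for some fixed $t_0$. This proves \eqref{growth}.

A symplectic matrix and its inverse have the same norm. Hence two times in the same interval at which $\|\Phi_\gamma\|\le e^R$ differ by at most $CR$. This is (J).

\subsection{Condition (E)}
This is trivial if $K=\emptyset$. If $K$ is normally hyperbolic, a point whose orbit stays in a given compact set for $|t|\le R$ lies within $Ce^{-cR}$ of $K$. The fibre $T_z^*X$ is Lagrangian, so at no point is its tangent space contained in that of the proper symplectic submanifold $\RR_+K$. Thus near each point of $K$ there is a smooth function on $S^*X$ that vanishes on $K$ and has nonzero derivative along the fibre. By compactness, (E) follows.

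\subsection{Condition (Q)}
For even metrics, the cutoff resolvent bound $O(\lambda^{-1}\log\lambda)$, and hence (Q), is known in the following cases.
\begin{itemize}
\item $K$ is empty, normally hyperbolic \cite{WZ,NZ2}, or hyperbolic with negative pressure \cite{NZ1}. The end is attached by the gluing theorem of \cite{DV1}.
\item $X$ is a negatively curved surface \cite{BD,Tao}.
\item $X$ is convex cocompact hyperbolic with line porous limit set. Here \cite{Co} and \cite[Appendix]{Tao} give a polynomial bound in a strip, and the semiclassical maximum principle \cite{Bu} gives the logarithmic bound on the real axis.
\end{itemize}
Evenness is irrelevant to (Q). Given $\Omega$, replace $g_0(x)$ by $g_0(x\chi(x/x_1))$ with $x_1$ small. The new metric is even, agrees with $g$ near $\Omega$, and has the same trapped set. It is negatively curved if $g$ is. For surfaces without evenness, see also \cite{Wa}.

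Theorem~\ref{thm:main} now gives (i) in all three cases, and Theorem~\ref{thm:super} gives the range $p<p_c$ in case (a). For case (c) we use the theorem of \cite{HSTZ} that, on any complete manifold of bounded geometry whose sectional curvatures are bounded above by a negative constant, \eqref{window} holds for all $q>2$. It is stated there for $\sqrt\Delta$, which is equivalent. Theorem~\ref{thm:transfer} then gives \eqref{restr} for all $p\in[1,2)$. \qed

\end{document}
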